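# Trivial handles in bounded genus: quotients of Lie type and the p-curvature conjecture for generic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the surjections from a closed surface group onto a finite simple group of Lie type, up to mapping classes, once the genus is large in terms of the rank. The bound on the genus does not depend on the field. We also prove that a complex representation of a surface group has finite image if every simple loop has finite order and the genus is large in terms of the dimension. This proves the Grothendieck–Katz p-curvature conjecture in each rank on generic curves of all sufficiently large genera.

## 1. Introduction

Let $\Sigma_g$ be a closed oriented surface of genus $g$ and let $\pi_g$ be its fundamental group. For a finite group $G$, the orbits of $\mathrm{Aut}^+(\pi_g)$ on $\mathrm{Epi}(\pi_g,G)$ correspond to the components of the moduli space of connected unramified $G$-covers of genus $g$ curves. The *Schur invariant* $\rho_*[\Sigma_g]\in H_2(G,\mathbb Z)$ is constant on orbits.

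### Previous results

* Livingston [Liv] and Dunfield–Thurston [DT] showed that the Schur invariant is complete when $g$ is large **in terms of $G$**. The argument of [DT] finds a handle on which $\rho$ is trivial once $g>|G|$. Cantat, Dupont and Martin-Baillon [CDM, §7] find such handles uniformly for groups with an abelian normal subgroup of bounded index and rank.
* For the once-punctured torus and $G=\mathrm{SL}_2(\mathbb F_p)$ with $p$ large, the orbits are known by work of Bourgain–Gamburd–Sarnak, Chen, Martin and Kingsbury-Neuschotz [BGS, Ch1, Ma, KN, Ch2]. According to [Ch2, §1.1], there is in general not even a conjectural description for a fixed surface.
* For free groups, Avni and Garion [AG] proved transitivity for groups of Lie type, with a bound depending only on the rank. This is a weak form of Wiegold's conjecture. For the corresponding questions about surfaces, see Lubotzky [Lu] and Funar–Lochak [FL].
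* Shankar [Sh] proved that, on a generic curve, vanishing p-curvatures force finite monodromy along simple loops. The p-curvature conjecture on generic curves was deduced in rank two by Patel, Shankar and Whang [PSW], and for reflective monodromy in genus zero by Whang [Wh].

### New results

Let $\mathcal C_r$ be the class consisting of:

* all finite simple or quasisimple groups of Lie type of rank at most $r$, twisted or not, over any finite field;
* all subgroups of $\mathrm{GL}_r(\mathbb F_p)$, for all primes $p$.

**Theorem A.** *For every $r$ there is $g_0(r)$ such that, for all $G\in\mathcal C_r$ and $g\ge g_0(r)$, the Schur invariant gives a bijection*
$$\mathrm{Epi}(\pi_g,G)/\mathrm{Aut}^+(\pi_g)\longrightarrow H_2(G,\mathbb Z).$$

Write $\Sigma_g^1$ for the surface of genus $g$ with one boundary component.

**Theorem B.** *For every $r$ there is $h(r)$ such that, for $g>h(r)$, every surjection from $\pi_1(\Sigma_g^1)$ onto a group in $\mathcal C_r$ is trivial on some embedded one-holed torus.*

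**Theorem C.** *Let $\Sigma$ be an oriented surface of genus $g>h(r)$ with finitely many punctures, possibly none. If $\rho:\pi_1\Sigma\to\mathrm{GL}_r(\mathbb C)$ sends every nonseparating simple loop to an element of finite order, then $\rho$ has finite image.*

*Consequently, the p-curvature conjecture holds for all connections of rank $r$ on a generic curve of genus $g>h(r)$, with any number of punctures.*

Here "generic" means, as in [Sh], that the base of the curve dominates the moduli space over $\mathbb Q$.

**Corollary D.** *Fix $n\ge2$, and let $g$ be large in terms of $n$ only.*

1. *For every prime $p\ge5$, the group $\mathrm{Aut}^+(\pi_g)$ is transitive on $\mathrm{Epi}(\pi_g,\mathrm{SL}_n(\mathbb F_p))$. Each such surjection lifts to $\mathrm{SL}_n(\mathbb Z)$.*
2. *For every prime $p\ge5$, the mapping class group acts as the full alternating group on the kernels of surjections $\pi_g\to\mathrm{PSL}_n(\mathbb F_p)$ with Schur invariant zero.*
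3. *If $\rho:\pi_g\to\mathrm{SL}_n(\mathbb C)$ has Zariski dense image, then its $\mathrm{Aut}^+(\pi_g)$-orbit is Zariski dense in $\mathrm{Hom}(\pi_g,\mathrm{SL}_n(\mathbb C))$.*

For comparison with (3), Landesman and Litt [LL] proved that the orbit in the character variety is infinite when $g\ge n^2$. Orbit closures for $n=2$ are studied in [GT].

Our bounds on the genus are not explicit, but they must depend on $r$. For every $g\ge2$, the group $\pi_g$ has characteristic simple quotients of Lie type [FL]. It also has representations with infinite image in which all simple loops have finite order [KS].

### The method

We adapt the argument of Konyagin, Shparlinski and Vyugin [KSV, §5] for Markoff triples, which develops [BGS]. It has three steps.

1. There are at most $T^2$ roots of unity of order at most $T$, so an orbit with many traces contains elements of large order.
2. Twisting along such an element sweeps out a coset of a large cyclic group.
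3. Many such cosets together overfill the set one started with.

In [KSV] the last step is conditional on a conjecture about intersections of these cosets. In large genus we can instead copy one well-chosen loop onto many disjoint handles (Lemma 3), and then *multiply* the cosets. The product cannot outgrow a maximal set of simple loops. The product theorem for groups of Lie type then forces a simple loop into the kernel.

The use of the Larsen–Pink theorem follows [AG], and the passage from many elements to many traces follows Helfgott [He].

## 2. Systems of handles

Put $[a,b]=aba^{-1}b^{-1}$. A *system* of genus $g(x)=g$ in a group is a sequence of pairs, called *handles*,
$$x=(a_1,b_1)\cdots(a_g,b_g).$$
Juxtaposition of systems means concatenation, and a *block* is a run of consecutive handles. Write $\langle x\rangle$ for the group generated by the entries and $\partial x=\prod_i[a_i,b_i]$. Write $x^t$ for the system with each entry $s$ replaced by $t^{-1}st$.

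A system is a homomorphism from the free group $\pi_1(\Sigma_g^1)$. Write $x\sim y$ if $x$ and $y$ differ by an automorphism of this free group fixing the boundary word. By the Dehn–Nielsen–Baer theorem, these automorphisms form the mapping class group of $\Sigma_g^1$. That group surjects onto $\mathrm{Aut}^+(\pi_g)$. It is generated by the Lickorish twists, each of which involves at most two consecutive handles [FM, Jo].

Equivalence preserves $\langle x\rangle$ and $\partial x$, and is compatible with concatenation and conjugation. We use the following moves:

$$(a,b)\sim(a,ba),\qquad (a,b)\sim(ab,b),\tag{1}$$
$$xy\sim y\,x^{\partial y},\qquad xy\sim y^{(\partial x)^{-1}}x,\tag{2}$$
$$(a,b)(c,d)\sim(ac,f)(fcf^{-1},df^{-1}),\qquad f=c^{-1}bc,\tag{3}$$
$$x\,(c,d)\sim(\partial x\cdot c,\,d)\,x^{d^{-1}}.\tag{4}$$

To verify a move, regard the old entries as free generators. The new entries generate the same free group, so they form a basis, and the boundary word is unchanged. For (3), the latter follows from
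$$[ac,f]\,fcf^{-1}=[a,b]\,c.\tag{5}$$

By (2), we can move any chosen handles, unchanged and in order, to either end of $x$. A block containing no chosen handle is then conjugated by an element of $\langle x\rangle$. A block with $\partial=1$ commutes with all blocks, up to equivalence.

Put $o=(1,1)$. Call $x$ *reducible* if $x\sim x'o$ for some $x'$. In that case $\langle x'\rangle=\langle x\rangle$. A system containing a reducible block is reducible.

Let $X(x)$ be the set of first entries of the systems equivalent to $x$, and put $Y(x)=X(x)\cup\{1\}$.

**Lemma 1.**

(a) *If $(a,b)$ is a handle of $x$, then $X(x)$ contains $a$ and the coset $ab\langle a\rangle$. Hence $Y(x)$ generates $\langle x\rangle$, and $|Y(x)|\ge\mathrm{ord}(a)$.*

(b) *$X(xy)$ contains $X(x)$, $X(y)$ and $X(x)X(y)$. Hence $Y(x)Y(y)\subseteq Y(xy)$.*

(c) *$x\,(1,d)\sim x\,(1,dt)$ for every $t\in\langle x\rangle$.*

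(d) *If $1\in X(y)$ and $\langle y\rangle\subseteq\langle x\rangle$, then $xy$ is reducible.*

*Proof.* (a) Move the handle to the front and use $(a,b)\sim(a,ba^j)\sim(aba^j,ba^j)$.

(b) The first two inclusions follow from (2). If $x\sim(a,b)x'$ and $y\sim(c,d)y'$, move $(a,b)$ and $(c,d)$ to the front and apply (3).

(c) Place $(1,d)$ directly after a handle $(a,b)$ of $x$. Move (3) gives $(a,b)(1,d)\sim(a,b)(1,db^{-1})$. Using (1) before and after, we can also multiply $d$ by $(ba)^{-1}$. These elements, over all handles of $x$, generate $\langle x\rangle$.

(d) We have $y\sim(1,d)y'$ with $d\in\langle x\rangle$. Apply (c). ∎

**Lemma 2.** *A system $x$ is reducible in each of the following cases:*

(a) *$|Y(x)|\le N$ and $g(x)>N^3$, for an integer $N$;*

(b) *$\langle x\rangle$ is cyclic and $g(x)>1$.*

*Proof.* (a) A handle $(a,b)$ is determined by the elements $a,ab\in Y(x)$. So some handle $(a,b)$ occurs at least $N+1$ times. Put $t=\mathrm{ord}(a)\le N$, and move $t+1$ copies to the front. The block $y$ formed by the last $t$ copies has $1=a^t\in X(y)$. Apply Lemma 1(d).

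(b) Euclid's algorithm, using (1), puts two handles in the form $(1,d)(1,d')$. Euclid's algorithm again, using Lemma 1(c), makes one of them trivial. ∎

**Lemma 3 (copying).** *Suppose $y_j\sim u_j(a_j,b_j)$ for $1\le j\le m$. Put $\tau_1=1$ and $\tau_{j+1}=\partial y_j\cdot\tau_j$. For any handle $(c,d)$ there is $d'$ such that*
$$y_m\cdots y_1\,(c,d)\sim(\tau_{m+1}c,d')\,z_m\cdots z_1,$$
*where each $z_j$ is conjugate to a system of the form $u_j\,(a_j\tau_jc,\,*)$.*

*Proof.* By (3), $y_1(c,d)\sim z\,(c',d')$, where $z=u_1(a_1c,*)$. By (5), $\partial z\cdot c'=\partial y_1\cdot c$. Move (4) turns this system into $(\tau_2c,d')z_1$, with $z_1$ conjugate to $z$. Repeat with $y_2,\dots,y_m$. ∎

The elements $\tau_j$ do not depend on the chosen decompositions of the $y_j$. We may therefore choose $c$ first and the $a_j$ afterwards.

We will also use the following observation, which we call **lifting**. Let $\phi$ be a homomorphism on $\langle x\rangle$. Suppose that every system of genus greater than $h$ generating $\phi(\langle x\rangle)$ is reducible. Reduce $\phi(x)$ repeatedly and apply the same moves to $x$. This gives $x\sim x'y$ with $g(x')\le h$ and $\langle y\rangle\subseteq\ker\phi$.

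## 3. Full systems

Let $\mathbf G$ be an adjoint simple algebraic group of dimension at most $e$ over an algebraically closed field $k$. In Sections 3 and 4, "bounded" means bounded in terms of $e$. We use five known results.

**(LP)** Larsen–Pink [LP, Theorems 0.5 and 0.6]. There is a representation $V$ of $\mathbf G$, defined over $\mathbb Z$ and depending only on the root system, with the following property. Suppose $\Gamma\le\mathbf G(k)$ is finite and every $\Gamma$-invariant subspace of $V$ is $\mathbf G$-invariant. Then $[\mathbf G^F,\mathbf G^F]\le\Gamma\le\mathbf G^F$ for a possibly twisted Frobenius map $F$, and $\Gamma_0=[\mathbf G^F,\mathbf G^F]$ is simple.

Thus $\Gamma_0$ is a simple group of Lie type of bounded rank. It is normal in $\Gamma$, with index at most a bounded integer $\kappa$.

**(PT)** The product theorem [BGT, PS]. There is $\varepsilon=\varepsilon(e)>0$ such that every generating set $B$ of $\Gamma_0$ satisfies $B^3=\Gamma_0$ or $|B^3|\ge\varepsilon|B|^{1+\varepsilon}$.

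**(LS)** Landazuri–Seitz [LaS]. The least degree $\lambda$ of a nontrivial complex representation of $\Gamma_0$ is at least $|\Gamma_0|^\beta$, where $\beta=\beta(e)>0$.

**(G)** Gowers [Go]. If three subsets of $\Gamma_0$ each have more than $|\Gamma_0|\lambda^{-1/3}$ elements, then their product is $\Gamma_0$.

**(R)** Ruzsa's inequalities [Ta, §3]. Finite nonempty subsets of a group satisfy $|UW||Z|\le|UZ||Z^{-1}W|$. Moreover, if $|A^3|\le K|A|$, then $|(A\cup A^{-1})^j|\le(2K)^{C_j}|A|$, where $C_j$ depends only on $j$.

Add the adjoint representation to $V$; this preserves (LP). Then $V$ has a nontrivial composition factor $V_0$. Since $\mathbf G(k)$ is simple, it acts faithfully on $V_0$.

Let $D$ be the dimension of the linear span of $\mathbf G(k)$ in $\mathrm{End}(V)$. For a system $x$, let $\mathcal A(x)\subseteq\mathrm{End}(V)$ be the algebra spanned by $\langle x\rangle$. Call $x$, or $\langle x\rangle$, *full* if $\dim\mathcal A(x)=D$. We record four facts.

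* Fullness is invariant under conjugation, and (LP) applies to every full finite group.
* A full group spans $\mathrm{End}(V_0)$, by Burnside's theorem.
* Some set of at most $D-1$ handles of $x$ generates $\mathcal A(x)$. Indeed, choose handles one at a time so that the dimension increases.
* The elements of $\mathbf G(k)$ whose image lies in $\mathcal A(x)$ form a closed subgroup $\mathbf M(x)$, which is proper unless $x$ is full. Its number of components is bounded, since the preimages in $\mathbf G$ of linear subspaces of $\mathrm{End}(V)$ form a family of finite type over $\mathbb Z$.

**Lemma 4 (mixing).** *A full system $x$ of genus at least $D(m+4D^3)$ is equivalent to a system $w\,y_m\cdots y_1$ in which every $y_j$ is full of genus $D$.*

*Proof.* Put $M=m+4D^3$. Among the systems equivalent to $x$, choose one with $M$ disjoint blocks of genus $D$ for which the sum of $\dim\mathcal A$ over these blocks is maximal.

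Choose at most $D$ handles forming a full system $w_0$, and move them to the right end. Let $s\ge M-D$ be the number of blocks containing none of these handles. After rearranging,
$$x\sim w'\,y_s\cdots y_1\,w_0,$$
where the $y_j$ are conjugates of those $s$ blocks. Suppose that $\nu$ of them are not full. Write $y_j\sim u_j(a_j,b_j)$ with $\mathcal A(u_j)=\mathcal A(y_j)$, and define $\tau_j$ as in Lemma 3.

Let $C\subseteq X(w_0)$ consist of $a,ab,aba$ for all handles $(a,b)$ of $w_0$. Then $|C|\le3D$, and $C^{-1}C$ contains all entries of $w_0$. So if $y_j$ is not full, then $\tau_jC\not\subseteq\mathbf M(y_j)$. Hence a single $c\in C$ satisfies $\tau_jc\notin\mathbf M(y_j)$ for at least $\nu/(3D)$ indices $j$.

Write $w_0\sim(c,d)w_0'$ and apply Lemma 3. Up to conjugation, $\mathcal A(z_j)$ contains $\mathcal A(y_j)$ and $a_j\tau_jc$, and hence also $\tau_jc$. The sum of the dimensions over these $s$ blocks has therefore increased by at least $\nu/(3D)$.

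Group the other handles to restore a total of $M$ blocks. The discarded blocks contributed at most $D^2$ to the sum, so maximality gives $\nu\le3D^3$. At least $M-D-3D^3\ge m$ of the $y_j$ are therefore full. Move $m$ of them to the right end. ∎

## 4. The main argument

**Proposition 5.** *There is a bounded $h$ such that every full system $x$ with $\langle x\rangle$ finite and $g(x)>h$ is reducible.*

*Proof.* Put $n=\dim V_0$ and $\alpha=1/(4n^3)$. Let $\eta>0$ be small in terms of $e$, and put
$$L=4\kappa+2,\qquad \ell=\lceil1/\eta\rceil,\qquad m=L^\ell.$$
Let $N_0$ be an integer that is large in terms of $e$ and $\eta$. Finally put
$$K=\max\{N_0^3+1,\ m(n^2+1)D\},\qquad h=K+D\big(m(n^2+1)+1+4D^3\big).$$

**Step 1: a maximal set.** Consider the decompositions $x\sim vu$ with $v$ full and $g(u)=K$. They exist, because at most $D$ handles suffice for fullness. Choose one for which
$$N=|Y(u)|$$
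is maximal. If $N\le N_0$, then $u$ is reducible by Lemma 2(a). So assume $N>N_0$.

**Step 2: many disjoint elements of large order.** By Lemma 4,
$$v\sim v_0\,y_m\cdots y_1,$$
where $v_0$ is full and each $y_j$ consists of $n^2+1$ full blocks of genus $D$. Write $y_j=s_jt_j$, where $s_j$ is the first of these blocks.

We claim that $X(t_j)$ spans $\mathrm{End}(V_0)$. Let $f_1,\dots,f_{n^2}$ be the blocks of $t_j$. Let $E_i$ be the span of $Y(f_1)\cdots Y(f_i)$, with $E_0$ the scalars. These spaces increase with $i$. If $E_i=E_{i+1}$, then $E_i$ is stable under right multiplication by the full group $\langle f_{i+1}\rangle$, so $E_i=\mathrm{End}(V_0)$. Thus $E_{n^2-1}=\mathrm{End}(V_0)$. The claim follows because
$$Y(f_1)\cdots Y(f_{n^2-1})X(f_{n^2})\subseteq X(t_j).$$

Put $T=N^\alpha$. The field $k$ has at most $T^2$ roots of unity of order at most $T$. So the elements of $\mathbf G(k)$ of order at most $T$ have at most $T^{2n}$ different traces on $V_0$.

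Fix $j$, and define $\tau_j$ as in Lemma 3. Choose $a^{(1)},\dots,a^{(n^2)}\in X(t_j)$ forming a basis of $\mathrm{End}(V_0)$. The trace form is nondegenerate and $V_0$ is faithful, so the map
$$c\longmapsto\big(\mathrm{tr}_{V_0}(a^{(i)}\tau_jc)\big)_{i\le n^2}$$
is injective on $\mathbf G(k)$. Hence there are at most $T^{2n^3}=\sqrt N$ elements $c$ for which every $a^{(i)}\tau_jc$ has order at most $T$.

Since $|X(u)|\ge N-1>m\sqrt N$, we can choose one $c\in X(u)$, and then elements $a_j\in X(t_j)$, such that
$$\mathrm{ord}(a_j\tau_jc)>T\qquad(1\le j\le m).$$
Write $u\sim(c,d)u'$ and $y_j\sim u_j(a_j,b_j)$, where $u_j$ begins with $s_j$. Lemma 3 gives
$$x\sim v_0\,(c',d')\,z\,u',\qquad z=z_m\cdots z_1.$$
Each $z_j$ is full, and $|Y(z_j)|>N^\alpha$ by Lemma 1(a).

We have $g(z)\le K\le g(zu')$. Move the first $K$ handles of $zu'$ to the right end. The rest of the system contains $v_0$, so it is full. Maximality of $N$ now gives
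$$|Y(z)|\le N.$$

**Step 3: growth must slow down.** We claim that $z$ contains a block $w=w_1\cdots w_L$, with each $w_i$ a nonempty concatenation of blocks $z_j$, such that
$$|Y(w_i)|\ge N^{-\eta}|Y(w)|\qquad(1\le i\le L).\tag{6}$$
Divide $z$ into $L$ equal parts. If (6) fails, pass to a part violating it and repeat. After $\ell$ failures we would reach a single $z_j$ with $|Y(z_j)|<N^{1-\ell\eta}\le1$, which is impossible.

**Step 4: the product theorem.** Write $U\lesssim U'$ if $U\le CN^{C\eta}U'$ for a constant $C$ depending only on $e$, and not on $\eta$ or $N_0$. Put
$$w'=w_2\cdots w_{L-1},\quad P=Y(w_1),\quad A=Y(w'),\quad Q=Y(w_L),\quad S=|Y(w)|.$$
The sets $P,A,Q$ contain $1$ and have size at least $N^{-\eta}S$. By Lemma 1(b), $|PAQ|\le S$. By (R),
$$|AP^{-1}|\le\frac{|AQ||PQ|}{|Q|}\lesssim S,\qquad |Q^{-1}A|\le\frac{|PQ||PA|}{|P|}\lesssim S,$$
$$|PA^2|\le\frac{|PAQ||Q^{-1}A|}{|Q|}\lesssim S,\qquad |A^3|\le\frac{|AP^{-1}||PA^2|}{|P|}\lesssim S\lesssim|A|.$$

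The group $\Gamma=\langle A\rangle=\langle w'\rangle$ is finite and full. Let $\Gamma_0$ be as in (LP), and put
$$B=(A\cup A^{-1})^{2\kappa}\cap\Gamma_0.$$
By Schreier's lemma, $B$ generates $\Gamma_0$. Some coset of $\Gamma_0$ contains at least $|A|/\kappa$ elements of $A$, so $|B|\ge|A|/\kappa$. Also $|B^3|\lesssim|A|$ by (R).

If $B^3\ne\Gamma_0$, then (PT) gives $N^{\alpha\varepsilon}\le|A|^\varepsilon\lesssim1$. This is false when $\eta$ is small and $N_0$ is large. Hence $B^3=\Gamma_0$, and by (6),
$$|\Gamma|\lesssim|A|\lesssim|X(w_i)|\qquad(1<i<L).$$
By (LS), $\lambda\ge(N^\alpha/\kappa)^\beta$. So, again for $\eta$ small and $N_0$ large,
$$|X(w_i)|>|\Gamma|\lambda^{-1/3}\qquad(1<i<L).\tag{7}$$

**Step 5: a trivial handle.** By (7), $\langle w_i\rangle\cap\Gamma_0$ has index less than $\lambda$ in $\Gamma_0$. Its coset permutation representation is therefore trivial. Thus $\Gamma_0\subseteq\langle w_i\rangle$ for $1<i<L$.

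Since $|\Gamma/\Gamma_0|\le\kappa$, some $\kappa$ of these $4\kappa$ blocks generate $\Gamma$. Moving them to the front gives
$$w'\sim w^*\,r_1\cdots r_{3\kappa},\qquad \langle w^*\rangle=\Gamma,$$
where the $r_i$ are $\Gamma$-conjugates of the other blocks.

By (7), each $X(r_i)$ has more than $|\Gamma_0|\lambda^{-1/3}$ elements in some coset of $\Gamma_0$. By (G) and the normality of $\Gamma_0$, the set
$$X(r_{3i-2})X(r_{3i-1})X(r_{3i})$$
contains a whole coset $\gamma_i\Gamma_0$, for each $1\le i\le\kappa$.

Two of the $\kappa+1$ products $1,\gamma_1,\gamma_1\gamma_2,\dots$ agree modulo $\Gamma_0$. So some nonempty product $\gamma_i\cdots\gamma_j$ lies in $\Gamma_0$. Lemma 1(b) gives $1\in X(r_1\cdots r_{3\kappa})$. By Lemma 1(d), $w'$ is reducible, and hence so is $x$. ∎

## 5. Proof of Theorem B

**Lemma 6.** *Let $\mathbf H$ be a connected linear algebraic group of dimension at most $e$ over $k$. Let $x$ be a system generating a finite subgroup of $\mathbf H(k)$. Then $x\sim x'y$, where $g(x')$ is bounded in terms of $e$ and $\langle y\rangle$ is unipotent.*

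*Proof.* If $\mathbf H$ is solvable, its quotient by the unipotent radical is a torus. Apply Lemma 2(b) and lifting to each coordinate of this torus in turn.

Otherwise, argue by induction on the dimension. Divide $\mathbf H$ by its radical, pass to the adjoint group, and project to a simple factor. This gives a surjection $\phi:\mathbf H\to\mathbf G$ whose kernel has at most $2^e$ components.

If $\phi(x)$ is full, put $\mathbf M=1$. By Proposition 5 and lifting, after setting aside boundedly many handles we may assume that $x$ lies in $\ker\phi$. If $\phi(x)$ is not full, put $\mathbf M=\mathbf M(\phi(x))$.

In both cases $x$ now lies in $\mathbf H_1=\phi^{-1}(\mathbf M)$. This group has smaller dimension than $\mathbf H$ and boundedly many components. Apply Lemma 2(a) and lifting to $\mathbf H_1/\mathbf H_1^\circ$, and then the induction hypothesis to $\mathbf H_1^\circ$. ∎

Let $h\ge1$. Say that a finite group $G$ has *property $(P_h)$* if there is a family $\mathcal L$ of subgroups, containing $G$ and closed under passing to larger subgroups, such that every system $x$ with $\langle x\rangle\in\mathcal L$ satisfies:

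(i) some set of at most $h$ handles of $x$ generates a member of $\mathcal L$;

(ii) if $g(x)>h$, then $x$ is reducible.

The next statement contains Theorem B.

**Proposition 7.** *There is $h=h(r)$ such that every $G\in\mathcal C_r$ has property $(P_h)$.*

*Proof.* First let $G\le\mathrm{GL}_r(\mathbb F_p)$. Take $\mathcal L$ to consist of all subgroups, so that (i) is trivial. Lemma 6 gives $x\sim x'y$, with $g(x')$ bounded and $\langle y\rangle$ a $p$-group of order at most $p^{r^2}$. This group has a subnormal series with at most $r^2$ cyclic factors. By Lemma 2(b) and lifting, all but $r^2$ handles of $y$ can be made trivial. This proves (ii).

Now let $G$ be quasisimple of Lie type, with centre $Z$, and put $\bar G=G/Z$. The order of $Z$ is bounded in terms of $r$. If $|G|$ is bounded, take all subgroups for $\mathcal L$ and use Lemma 2(a). So we may assume that $|\bar G|$ is large.

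The group $\bar G$ embeds in an adjoint simple algebraic group $\mathbf G$ of bounded dimension. Choose such an embedding with $\dim\mathbf G$ minimal. We claim that $\bar G$ is full.

If not, $\bar G$ lies in a proper closed subgroup $\mathbf M$ with boundedly many components. Being simple and large, it lies in $\mathbf M^\circ$. The map from $\mathbf M^\circ$ to the product of its adjoint simple factors has solvable kernel. So $\bar G$ embeds in one of those factors, contradicting minimality.

Let $\mathcal L$ consist of the subgroups of $G$ with full image in $\bar G$. Then (i) holds for $h\ge D$. For (ii), Proposition 5 and lifting put all but boundedly many handles in $Z$, and Lemma 2(a) applies to those handles. ∎

## 6. Proof of Theorem A

We show that trivial handles can be cancelled. The passage from local to global cancellation is in the spirit of Putman [Pu].

**Proposition 8.** *Suppose $G$ has property $(P_h)$. Let $x,x'$ be systems of genus $g\ge7h+2$ that generate $G$. If $xo\sim x'o$, then $x\sim x'$.*

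*Proof.* We first prove a local statement:

(∗) If $uo\sim u'o$, $\langle u\rangle\in\mathcal L$, $g(u)\ge3h$ and $g(v)\ge h+1$, then $uv\sim u'v$.

By (ii), the group $H=\langle u\rangle=\langle u'\rangle$ has generators $d_1,\dots,d_{2h}$. Put $t=(1,d_1)\cdots(1,d_{2h})$, so that $\partial t=1$.

In a system whose group contains $H$, property (ii) makes all but $h$ handles trivial. If there are at least $2h$ trivial handles, Lemma 1(c) converts $2h$ of them into $t$. Hence
$$u\sim u_1t,\qquad u'\sim u_1't,\qquad tv\sim t\,o\,v_1$$
for suitable $u_1,u_1',v_1$. Therefore
$$uv\sim u_1tv\sim u_1t\,o\,v_1\sim u\,o\,v_1\sim u'\,o\,v_1\sim u_1't\,o\,v_1\sim u_1'tv\sim u'v,$$
which proves (∗).

Now let $s$ be any system of genus $g+1$ generating $G$. For a set $I$ of indices, let $s_I$ be the system of handles indexed by $I$. Moving them to the front gives $s\sim s_I\,s^I$. Here $s^I$ consists of the other handles, with handle $j$ conjugated by $\partial s_{I\cap(j,\infty)}$.

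Call $I$ *admissible* if $\langle s_I\rangle\in\mathcal L$ and $3h+1\le|I|\le6h+2$. For such $I$, write $s_I\sim uo$, and let $\mathrm{red}(s,I)$ be the equivalence class of $u\,s^I$. Since $g(s^I)\ge h+1$, statement (∗) shows that this class does not depend on $u$.

*Independence of $I$.* Suppose $I\subseteq J$ are admissible. In $s^I$, move the handles indexed by $J\setminus I$ to the front. The result is exactly $(s_J)^I s^J$, because the two successive conjugators of a handle $j\notin J$ multiply to $\partial s_{J\cap(j,\infty)}$. Also $s_J\sim u\,(s_J)^I o$. Hence
$$\mathrm{red}(s,J)=[u\,(s_J)^Is^J]=[u\,s^I]=\mathrm{red}(s,I).$$
By (i), there are admissible sets of size $3h+1$ containing any two prescribed indices. The union of two admissible sets of this size is admissible. So they all give the same class, which we call $\mathrm{red}(s)$.

*Invariance.* Suppose a mapping class involves only handles $i$ and $i+1$. Choose $I$ containing both. The mapping class replaces $s_I$ by an equivalent system. It leaves $s^I$ unchanged, because it preserves the product of the two commutators. Such mapping classes generate the whole group, so $\mathrm{red}(s)$ depends only on the equivalence class of $s$.

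Finally, choosing $I$ to contain the last index shows that $\mathrm{red}(xo)=[x]$. Likewise $\mathrm{red}(x'o)=[x']$. ∎

*Proof of Theorem A.* Take $g_0=7h(r)+2$. The orbits in the theorem are the equivalence classes of generating systems with $\partial x=1$. Adding or removing a handle $(1,d)$ does not change the Schur invariant.

Every class in $H_2(G,\mathbb Z)$ is represented by some closed connected surface. Add handles $(1,d)$ so that the corresponding system generates $G$. Then add trivial handles, or remove them using Proposition 7, to reach genus $g$. This proves surjectivity.

Livingston's theorem ([Liv]; see also [DT, §6]) states that two surjections onto $G$ with the same Schur invariant become equivalent after adding enough trivial handles. Proposition 8 removes those handles one at a time. This proves injectivity. ∎

## 7. Proofs of Theorem C and Corollary D

*Proof of Theorem C.* The matrix entries of the image of $\rho$ lie in a finitely generated ring. By Cassels' theorem [Ca], this ring embeds in $\mathbb Z_p$ for some odd prime $p$.

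Reduce $\rho$ modulo $p$, and apply Theorem B to a subsurface $\Sigma_g^1\subset\Sigma$. We obtain a handle whose two generators map into the kernel of $\mathrm{GL}_r(\mathbb Z_p)\to\mathrm{GL}_r(\mathbb F_p)$. This kernel is torsion-free. The two generators are nonseparating simple loops, so their images have finite order. Hence $\rho$ itself is trivial on the handle.

Thus $\rho$ factors through the fundamental group of the surface $\Sigma'$ obtained by collapsing the handle. We recover $\Sigma$ by attaching a tube to $\Sigma'$ at two points $P,Q$ of a small disc.

Take any loop in $\Sigma'$ based at $Q$ and avoiding $P$. Drag $Q$ around it by an isotopy of $\Sigma'$ fixing $P$. The short arc from $P$ to $Q$ becomes an embedded arc, homotopic in $\Sigma'$ to the short arc followed by the loop. Closing it through the tube gives a nonseparating simple loop in $\Sigma$ with the same monodromy, up to conjugacy.

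Every element of the image of $\rho$ therefore has finite order. By Schur's theorem, a finitely generated torsion subgroup of $\mathrm{GL}_r(\mathbb C)$ is finite.

For the last assertion, consider a connection on a generic curve whose p-curvatures vanish for almost all $p$. By [Sh, Theorems 1.1 and 1.3], every simple loop has finite monodromy. So the monodromy group is finite. The connection has regular singularities by Katz's theorem (see [Sh, §1]), so it has a full set of algebraic solutions. ∎

*Proof of Corollary D.* (1) For $p\ge5$, Steinberg's theorem gives $H_2(\mathrm{SL}_n(\mathbb F_p),\mathbb Z)=0$. So Theorem A gives transitivity. Some surjection factors through a free group, and hence they all do. They therefore lift along the surjection $\mathrm{SL}_n(\mathbb Z)\to\mathrm{SL}_n(\mathbb F_p)$.

(2) We argue as in [DT, §7]. Put $G=\mathrm{PSL}_n(\mathbb F_p)$. By Hall's lemma, six distinct kernels give a surjection onto $G^6$. Its Schur invariant is zero, by the Künneth formula and the perfectness of $G$. Since $G^6\le\mathrm{GL}_{6n^2}(\mathbb F_p)$, Theorem A shows that the action is 6-transitive.

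By the classification of finite simple groups, a 6-transitive group contains the alternating group. The mapping class group is perfect for $g\ge3$, so its image is exactly the alternating group.

(3) Let $W$ be the Zariski closure of the orbit. Choose a finitely generated ring $R\subset\mathbb C$ over which $\rho$ and $W$ are defined. After inverting one element of $R$, the reduction of $W$ along any homomorphism $R\to\mathbb F_p$ has $O(p^{\dim W})$ rational points.

By the Nori–Weisfeiler strong approximation theorem [LuS, Window 9], for infinitely many $p$ some such reduction of $\rho$ is onto $\mathrm{SL}_n(\mathbb F_p)$. By (1), the corresponding reduction of $W$ contains all surjections. By Liebeck and Shalev [LiS], their number is $\gg p^{(2g-1)(n^2-1)}$.

So $\dim W\ge(2g-1)(n^2-1)$. The variety $\mathrm{Hom}(\pi_g,\mathrm{SL}_n(\mathbb C))$ is irreducible of this dimension [RBC], and therefore equals $W$. ∎
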